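\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ph}{\varphi}
\newcommand{\lev}{\mathcal L}

\begin{document}

\title[Denominators of quasi-polynomial degree]
{Denominators of quasi-polynomial degree in Hilbert's 17th problem for sparse forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary: 11E25, 12D15, 14P99; Secondary: 32A25, 90C23}

\begin{abstract}
Reznick showed that no single denominator serves for all psd forms of degree
$m$ in $n$ variables, unless they are all sums of squares. We show that a
denominator adapted to the form can have low degree. Suppose $p$ is positive
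definite, its graph has treewidth $w$, and $\ep$ is the ratio of its minimum to
its maximum on the sphere. Then $p$ has a positive definite denominator of degree
$(nm\log(e/\ep))^{O((w+1)\log n)}$. For bounded treewidth this is
quasi-polynomial in $n$, $m$ and $\log(1/\ep)$. It follows from a
Positivstellensatz whose degree bound is polynomial in the size of the system
and in the number of digits of its margin, with an exponent that depends only on
the tree-depth.
\end{abstract}

\maketitle

\section{Introduction}

A real form $p(x_1,\dots,x_n)$ of even degree $m\ge2$, with $n\ge2$, is {\it
psd} if it takes no negative value on $\rr^n$, and {\it pd} if moreover it
vanishes only at the origin. A real polynomial is {\it sos} if it is a sum of
squares of real polynomials. Hilbert \cite{Hi} proved that a psd form need not be
sos. Artin \cite{Ar} solved Hilbert's 17th Problem by showing that for each psd
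$p$ there is a non-zero sos form $h$ such that $hp$ is sos. We call such an $h$ a
{\it denominator} for $p$, since $h^2p=h\cdot hp$ is then sos. For pd $p$, put
$$
\ep(p)=\frac{\min\{p(u):u\in S^{n-1}\}}{\max\{p(u):u\in S^{n-1}\}} .
$$
For any polynomial $f$, let $\|f\|_1$ be the sum of the absolute values of its
coefficients.

We need two measures of sparsity. The {\it graph} of $p$ has the variables as
its vertices, and two variables are adjacent if they occur in a common monomial.
A {\it tree decomposition} of a graph assigns a set of vertices (a ``bag'') to
each node of a tree. Every edge must lie in a bag, and the bags containing a
given vertex must form a non-empty subtree. The {\it treewidth} is the least $w$
for which there is a tree decomposition with bags of size at most $w+1$. For
example, a sum of forms in $w+1$ consecutive variables has treewidth at most $w$.

A list of polynomials has {\it depth at most $t$} if the variables can be
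arranged as the nodes of a rooted forest in the following way. Each path from a
root to a leaf has at most $t$ nodes, and the variables of each polynomial lie on
one such path. Suppose there are $n$ variables, and those of each polynomial lie
in a bag of a tree decomposition with bags of size at most $w+1$. Repeated
removal of a central bag then shows that the depth is at most
$(w+1)(1+\log_2n)$; see \cite{BGHK}.

How large must the degree of a denominator be? In particular, can it be kept far
below $2^n$ when $p$ comes exponentially close to having a zero? We show that
it can, for forms of bounded treewidth. We do not settle the question for all
forms, and our bounds say nothing about forms with non-trivial real zeros.

\section{What is known about the degree}

One line of work fixes the denominator in advance. Following P\'olya \cite{Po},
Reznick \cite{Re1} proved that $(\sum x_j^2)^Np$ is sos for some $N$ of order
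$nm^2/\ep(p)$. For fixed $(n,m)$, the dependence on $\ep(p)$ was improved to
$\ep(p)^{-1/2}$ by Fang and Fawzi \cite{FF}, and the order $\ep(p)^{-1/4}$ has
recently been announced in \cite{Bl}. Some such dependence is unavoidable.
Reznick \cite{Re2} showed that, whenever there are psd forms of degree $m$ in $n$
variables which are not sos, no finite set of denominators serves for all of
them.

A second line of work lets the denominator depend on $p$. Lombardi, Perrucci and
Roy \cite{LPR} bound its degree, for every psd form, by a tower of five
exponentials. Blekherman, Gouveia and Pfeiffer \cite{BGP} give quartics for which
the degree is at least linear in $n$. Sharp bounds are known on curves
\cite{BSV}. For the Positivstellensatz of Krivine and Stengle \cite{Kr,St} in
general, Grigoriev and Vorobjov \cite{GV} give exponential lower bounds.

Bounded treewidth is a standard hypothesis in polynomial optimization. Under it,
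Mai, Magron and Lasserre \cite{MML} prove a sparse version of \cite{Re1}. Korda,
Magron and R\'{\i}os-Zertuche \cite{KMR} bound the degrees of sparse
certificates without denominators, and Bienstock and Mu\~noz \cite{BM} construct
approximating linear programs. The bounds in the last two papers are powers of
the reciprocal of the margin. Thus, when $\ep(p)=2^{-n}$, each of the upper bounds
mentioned in this section for forms in $n$ variables is at least exponential in
$n$, even if the graph of $p$ is a path.

\section{New theorems}

In the three statements below, $C$ is an absolute constant.

\begin{theorem}\label{forms}
Let $p$ be a pd form of degree $m$ in $n$ variables whose graph has treewidth
$w$. Then there is a pd sos form $h$ such that $hp$ is sos and
$$
\deg h\le\Bigl(nm\log\frac e{\ep(p)}\Bigr)^{C\min\{n,\ (w+1)\log n\}}.
$$
\end{theorem}

Suppose that $m$ and $\log(1/\ep(p))$ are bounded by a power of $n$. The degree
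is then $n^{O(\log n)}$ for bounded treewidth. It is $\exp O(\sqrt n\log^2n)$ for
planar graphs, which have treewidth $O(\sqrt n)$. The denominator itself is not
claimed to be sparse.

Theorem \ref{forms} comes from the following effective Positivstellensatz.
Equations may be included in it as pairs of inequalities. No regularity of the
constraints is assumed.

\begin{theorem}\label{psatz}
Let $q_1,\dots,q_s\in\rr[x_1,\dots,x_n]$ have depth at most $t$, with
$\deg q_j\le m$ and $\|q_j\|_1\le1$, where $m\ge1$. Let $0<\de\le1$, and suppose
that $\min_jq_j(x)\le-\de$ for every $x\in[-1,1]^n$. Put $q_{s+i}=1-x_i^2$ for
$1\le i\le n$. Then
$$
-1=\sum_{J\subseteq\{1,\dots,s+n\}}\sigma_J\prod_{j\in J}q_j ,
$$
where each $\sigma_J$ is sos and each term has degree at most
$(2nsm\log(e/\de))^{Ct}$.
\end{theorem}

Theorem \ref{psatz} also applies to some forms whose graph is complete.

\begin{corollary}\label{rank}
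Let $p$ be a pd form of degree $m$. Suppose that, for each $k$, $p$ is a sum of at
most $w$ products $f(x_1,\dots,x_k)g(x_{k+1},\dots,x_n)$ of real polynomials.
Then $p$ has a pd denominator of degree at most
$(wnm\log(e/\ep(p)))^{Cw\log n}$.
\end{corollary}

Here is the idea of the proof. For a vector $g=(g_1,\dots,g_r)$ of real
polynomials, write $g\cdot g=\sum g_i^2$ and $|g|^2=\sum|g_i|^2$. These agree at
real points. Suppose that $|g\cdot g|$ is distinctly smaller than $|g|^2$ near
the complex zeros of a system of equations. Then Skoda's division theorem makes
$-1$ a sum of squares modulo the equations (Proposition \ref{division}).

We take for $g$ an orthonormal basis of a weighted Bergman space. This works if
each zero $z$ is far from $\bar z$ in the K\"ahler metric of the weight. Now
along a path from $z$ to $\bar z$, any given coordinate is real somewhere. If a
short path could be replaced by a short path inside that real slice, we could make
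the coordinates real one after another, and reach an approximate real zero.
Lemma \ref{slice} constructs a weight for which this replacement is possible, at
a polynomial cost in degree. Different branches of the forest are treated at the
same time, so the cost is paid only $t$ times.

Skoda's theorem was used for degree bounds in the complex Nullstellensatz by
Brownawell \cite{Br}. Bergman kernels were used to produce Hermitian sums of
squares by Catlin and D'Angelo \cite{CD}. Lemma \ref{decay} is an estimate of the
type proved by Delin \cite{De}. The functions $\Phi_\be$ of Lemma \ref{slice} are
close relatives of those used by Berndtsson \cite{Be}, after Kiselman, to
attenuate the singularities of plurisubharmonic functions.

\section{Some facts about Bergman kernels}

We abbreviate ``plurisubharmonic'' to {\it psh}, and write
$|y|_\infty=\max|y_j|$. A smooth psh function $\ph$ on $\cc^n$ has the Levi form
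$$
\lev_\ph(y;\zeta)=\sum_{j,k}\frac{\partial^2\ph}{\partial y_j\partial\bar y_k}(y)
\,\zeta_j\bar\zeta_k\ge0 .
$$
The {\it $\ph$-length} of a piecewise smooth path $\gamma$ is
$\int\lev_\ph(\gamma;\gamma')^{1/2}$. The {\it $\ph$-distance} between two points
is the infimum of the $\ph$-lengths of the paths joining them.

For a continuous weight $\psi$, let $H(\psi)$ be the Hilbert space of entire
functions with $\|g\|^2=\int|g|^2e^{-\psi}<\infty$, the integral being with
respect to Lebesgue measure. If $\psi\le D\log(1+|y|^2)+O(1)$, its elements are
polynomials of degree at most $D$. Let $K(y,y')$ be its reproducing kernel, so
that $K(y):=K(y,y)=\sup\{|g(y)|^2:\|g\|\le1\}$. Suppose $K(y)>0$ for all $y$.
Then $\log K$ is smooth and psh, and
\begin{equation}\label{levi}
K(y)\,\lev_{\log K}(y;\zeta)=\sup\{|\partial_\zeta g(y)|^2:\ g(y)=0,\ \|g\|\le1\}.
\end{equation}
The {\it angle} $\alpha\in[0,\pi/2]$ between $y$ and $y'$ is defined by
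$|K(y,y')|^2=K(y)K(y')\cos^2\alpha$. Thus
\begin{equation}\label{angle}
K(y)\sin^2\alpha=\sup\{|g(y)|^2:\ g(y')=0,\ \|g\|\le1\}.
\end{equation}
The angle is the Fubini--Study distance between the two evaluation functionals,
and $\lev_{\log K}$ is the pull-back of the Fubini--Study metric. So the angle is
at most the $(\log K)$-distance. Finally, if $\psi\le\psi(y)+2$ on the polydisc
$\Delta$ of radius $r$ about $y$, the orthogonality of monomials gives
\begin{equation}\label{mean}
|g(y)|^2+\frac{r^2}2\sum_j|\partial_jg(y)|^2\le
\frac{e^{\psi(y)+2}}{(\pi r^2)^n}\int_\Delta|g|^2e^{-\psi}.
\end{equation}

We shall use four published theorems, in the following forms.

\smallskip
\noindent{\bf (H)} (H\"ormander \cite{Ho}; see also \cite{Dem}.) Let $\psi$ be
smooth and strictly psh on $\cc^n$, and let $P$ be the orthogonal projection of
$L^2(e^{-\psi})$ onto $H(\psi)$. For locally Lipschitz $v\in L^2(e^{-\psi})$,
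$$
\|v-Pv\|^2\le\int|\bar\partial v|_\psi^2\,e^{-\psi},
$$
where $|\cdot|_\psi$ is the norm dual to $\lev_\psi$.

\smallskip
\noindent{\bf (O)} (Ohsawa's version \cite{Oh} of the Ohsawa--Takegoshi theorem.)
There is an absolute constant $C_0\ge1$ with the following property. If
$\psi(x,y)$ is continuous and psh on $\cc\times\cc^n$, $n\ge0$, then each
$g\in H(\psi(x_0,\cdot))$ has an entire extension $G$, with $G(x_0,\cdot)=g$,
such that
$$
\int\frac{|G|^2e^{-\psi}}{(1+|x-x_0|^2)^2}\le C_0\int|g|^2e^{-\psi(x_0,\cdot)}.
$$

\noindent{\bf (B)} (Berndtsson \cite[Theorem 1.1]{Be}.) If $\psi(\tau,y)$ is psh
on $\cc^k\times\cc^n$ and $K_\tau$ is the kernel of $H(\psi(\tau,\cdot))$, then
$\log K_\tau(y)$ is psh in $(\tau,y)$, or identically $-\infty$.

\smallskip
\noindent{\bf (S)} (Skoda \cite{Sk}.) Let $\Gamma=(\Gamma_1,\dots,\Gamma_r)$,
$r\ge2$, and $f$ be entire on $\cc^N$, and let $\psi$ be psh. If
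$I=\int|f|^2|\Gamma|^{-2N-4}e^{-\psi}$ is finite, then $f=\sum h_i\Gamma_i$ with
$h_i$ entire and
$$
\sum_i\int|h_i|^2|\Gamma|^{-2N-2}e^{-\psi}\le(N+1)I .
$$
(In Skoda's notation, $q=\min(N,r-1)$ and $\alpha=(N+1)/q$.)

\smallskip
We record two consequences of (O). First, rescale $x$ and use
$e^{-u}\le2(1+u)^{-2}$ for $u\ge0$. With $C_1=2C_0$, we find for each $\be>0$ an
extension $G$ such that
\begin{equation}\label{gauss}
\int|G|^2e^{-\psi-\be|x-x_0|^2}\le\frac{C_1}\be\int|g|^2e^{-\psi(x_0,\cdot)}.
\end{equation}
Second, suppose that $\psi_1(u)=\psi(u)-2\sum\log(1+|u_j|^2)$ is psh on $\cc^n$.
Extend the constant $1$ from a point $y$, one variable at a time. This gives $g$
with $g(y)=1$ and
$$
\int|g|^2e^{-\psi_1}\prod_j(1+|u_j-y_j|^2)^{-2}\le C_0^ne^{-\psi_1(y)}.
$$
Now $1+|u_j-y_j|^2\le2(1+|u_j|^2)(1+|y_j|^2)$. Hence the kernel of $H(\psi)$ is
positive everywhere on the diagonal, and there is an absolute constant $C_2$ with
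\begin{equation}\label{lower}
K(y)\ge C_2^{-n}e^{\psi(y)}\qquad(|y|_\infty\le4).
\end{equation}

\section{Separating a point from its conjugate}

In this section $B$ is an integer larger than a suitable absolute constant, and
every space $\cc^n$ of variables has $n\le B$. Numerical inequalities are asserted
for such $B$. Put $A=B^{12}$.

We consider real functions $\ph(\tau;y)$ of two groups of complex variables, of
which the first may be empty. Levi forms, lengths and distances refer to $y$,
with the {\it parameters} $\tau$ fixed. We say that $\ph$ has {\it size $D$},
where $D\ge1$, if the following hold.
\begin{itemize}
\item[(i)] $\ph$ is psh in $(\tau,y)$, and $\ph(\bar\tau;\bar y)=\ph(\tau;y)$.
\item[(ii)] $\ph\le D\log(1+|\tau|^2+|y|^2)+O(1)$, and $\ph$ is globally
Lipschitz in $(\tau,y)$ with constant $De^{B^2}$.
\item[(iii)] $\ph$ is smooth in $y$, and $\lev_\ph(y;\zeta)\le De^{B^4}|\zeta|^2$
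when $|y|_\infty\le4$.
\end{itemize}
Sizes add when functions are added. We call $\ph$ {\it strict} if
$\ph-\sum\log(1+|y_j|^2)$ is psh in $y$. In that case (\ref{lower}) applies to
$\psi=A\ph(\tau;\cdot)$.

\begin{lemma}\label{decay}
Let $\ph$ be strict of size $D$, with $AD\le e^{B^2}$. Fix $\tau$, and let $K$ be
the kernel of $H=H(\psi)$, where $\psi=A\ph(\tau;\cdot)$. If
$|y|_\infty,|y'|_\infty\le3$ and the $\ph$-distance from $y$ to $y'$ is at least
$1$, then $|K(y,y')|^2\le\frac14K(y)K(y')$.
\end{lemma}

\begin{proof}
Let $\rho$ be the minimum of $1$ and the $\ph$-distance from $y$, and put
$\chi=\exp(B^6\rho)$. Almost everywhere we have
$|\bar\partial\rho|_\psi\le1/(2\sqrt A)$, and so
$|\bar\partial\chi^{\pm1}|_\psi\le\frac12\chi^{\pm1}$. By (H), every $v$ in
$\chi H$ or in $\chi^{-1}H$ satisfies
$$
\|v-Pv\|\le\tfrac12\|v\|,\qquad\text{hence}\qquad\|Pv\|^2\ge\tfrac34\|v\|^2 .
$$
Since $H$ has finite dimension, $P$ maps $\chi^{-1}H$ onto $H$. Let
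$v=\chi K(\cdot,y)$, and choose $g\in H$ such that $v'=\chi^{-1}g$ has $Pv'=Pv$.
Then $v'\ne0$, and
\begin{equation}\label{pair}
|g(y)|=|\langle v',v\rangle|\ge\|Pv\|\,\|Pv'\|-\tfrac14\|v\|\,\|v'\|
\ge\tfrac12\|v\|\,\|v'\| .
\end{equation}

Let $\Delta,\Delta'$ be the polydiscs of radius $e^{-2B^4}$ about $y,y'$. By (ii)
and (iii), on each of them $\psi$ and $B^6\rho$ differ by at most $1$ from their
values at the center. Put $E=e^{3B^5}$. By (\ref{mean}) and (\ref{lower}),
$$
|f(y)|^2\le E^2K(y)\int_\Delta|f|^2e^{-\psi}\qquad(f\in H),
$$
and likewise for $y'$ and $\Delta'$. On $\Delta$ we have $\chi\le e$, so
$|g(y)|\le eEK(y)^{1/2}\|v'\|$. Thus $\|v\|\le2eEK(y)^{1/2}$ by (\ref{pair}). On
$\Delta'$ we have $\chi\ge e^{B^6-1}$. Therefore
$$
|K(y',y)|\le EK(y')^{1/2}e^{1-B^6}\|v\|\le
2e^{2+6B^5-B^6}\bigl(K(y)K(y')\bigr)^{1/2},
$$
and the numerical factor is at most $\frac12$.
\end{proof}

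The next lemma is the main step. It moves one variable $x$ from the parameters
to the second group. Put $\eta=1/(16\sqrt{C_1})$.

\begin{lemma}\label{slice}
Let $\ph(\tau,x;y)$ be strict of size $D$, with $x\in\cc$ and $AD\le e^{B^2}$.
There is a function $\ph^\sharp(\tau;x,y)$ of size $B^{15}D$ with the following
property. Fix $\tau$. Let $\gamma$ be a path from $(x_0,y)$ to $(x_0,y')$, where
$|y|_\infty,|y'|_\infty\le3$. Suppose that its $\ph^\sharp$-length and
$\int_\gamma|dx|$ are both at most $\eta$. Then the
$\ph(\tau,x_0;\cdot)$-distance from $y$ to $y'$ is less than $1$.
\end{lemma}

\begin{proof}
Put $\psi=A\ph$, $\lambda=e^{2B^2}$, $M=4B^2$, and $\be_k=e^k$ for $0\le k\le M$.
Then $\psi$ has Lipschitz constant $\lambda$, and $\be_M=\lambda^2$. For
$c\in\cc$ and $\be\ge1$, let $K_{\be,c}$ be the kernel of $H(\psi+\be|x-c|^2)$ in
the variables $(x,y)$. Let $K^0_x$ be the kernel of $H(\psi(\tau,x;\cdot))$ in
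the variables $y$. By (\ref{gauss}),
\begin{equation}\label{below}
K_{\be,x}(x,y)\ge\be K^0_x(y)/C_1>0 .
\end{equation}
Define
$$
\Phi_\be(\tau;x,y)=\log K_{\be,x}(x,y)-\log\be .
$$
Multiplication by $\exp(\be x\bar c-\be|c|^2/2)$ is an isometry from the space
with center $c$ onto the space with center $0$. Hence
$\Phi_\be=\log K_{\be,0}-\be|x|^2-\log\be$. In particular $\Phi_\be$ is smooth in
$(x,y)$, and for each fixed $c$,
\begin{equation}\label{gauge}
\lev_{\log K_{\be,c}}=\lev_{\Phi_\be}+\be|dx|^2 .
\end{equation}
We set
$$
\ph^\sharp=\int_1^{\be_M}\Phi_\be\,\frac{d\be}\be+
\sum_{k=0}^M\Bigl(\Phi_{\be_k}+\log\bigl(e^{\Phi_{\be_k}}+e^{\Phi_{\be_M}}\bigr)\Bigr),
\qquad h_k=\Phi_{\be_k}-\Phi_{\be_M}.
$$

{\it The size of $\ph^\sharp$.} Let $1\le\be\le\be_M$. By (B),
$\log K_{\be,c}(x,y)$ is psh in $(\tau,c,x,y)$. Setting $c=x$, we see that
$\Phi_\be$ satisfies (i). Next, $K_{\be,x}(x,y)$ is the value at the origin of the
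kernel for the weight
$$
(u,v)\mapsto\psi(\tau,x+u;y+v)+\be|u|^2 .
$$
A change of at most $a$ in a weight changes the logarithm of its kernel by at
most $a$. So $\Phi_\be$ has the same Lipschitz constant as $\psi$. Now apply
(\ref{mean}) to this weight with $r=1/(B\lambda)$. It shows that
$\Phi_\be\le\psi+O(1)$, uniformly in $\be$. Together with (\ref{levi}),
(\ref{lower}), (\ref{below}) and (\ref{gauge}), it also shows that
$$
\lev_{\Phi_\be}\le e^{O(B^3)}|\zeta|^2\le e^{B^4}|\zeta|^2\qquad(|y|_\infty\le4).
$$
Thus $\Phi_\be$ has size $AD$. The Levi form of
$\log(e^{\Phi_{\be_k}}+e^{\Phi_{\be_M}})$ is
\begin{equation}\label{sum}
\theta\lev_{\Phi_{\be_k}}+(1-\theta)\lev_{\Phi_{\be_M}}
+\theta(1-\theta)|\partial h_k|^2,\qquad\theta=\frac{e^{h_k}}{1+e^{h_k}},
\end{equation}
and $|\partial h_k(\zeta)|\le\lambda|\zeta|$, so this function also has size
$AD$.

The function $K_{\be,0}(x,y)$ is positive and increases with $\be$. By Cauchy's
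estimates, each derivative of $\Phi_\be$ in $(x,y)$ is therefore locally bounded,
uniformly for $1\le\be\le\be_M$, and we may differentiate under the integral
sign. It follows that $\ph^\sharp$ has size $(3M+2)AD\le B^{15}D$.

{\it A lower bound for the Levi form.} We claim that
\begin{equation}\label{key}
\lev_{\ph^\sharp}\ge\be_kh_k\,|dx|^2\qquad(0\le k\le M).
\end{equation}
Fix a point $Z=(c,y_0)$, and let $\kappa(\be)=\log K_{\be,c}(Z)$. This is an
increasing function of $\be$. Suppose it is differentiable at $\be$. Let $g$ be a
unit vector of $H(\psi+\be|x-c|^2)$ with $|g(Z)|^2=K_{\be,c}(Z)$. Let $\mu$ be
the probability measure with density $|g|^2e^{-\psi-\be|x-c|^2}$, and let
$V=\int|x-c|^2\,d\mu$. Testing the kernel for $\be+a$, $a>0$, against $g$, we get
$$
\kappa(\be+a)-\kappa(\be)\ge-\log\int e^{-a|x-c|^2}d\mu
\ge\int\bigl(1-e^{-a|x-c|^2}\bigr)\,d\mu .
$$
Hence $V\le\kappa'(\be)$, by Fatou's lemma.

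The function $(x-c)g$ vanishes at $Z$ and has squared norm $V$. So (\ref{levi})
and (\ref{gauge}) give $\lev_{\Phi_\be}\ge(1/V-\be)|dx|^2$ at $Z$. Since
$1/V-\be\ge\be(1-\be V)$ and $\Phi_\be$ is psh, we have at $Z$, for almost every
$\be\ge\be_k$,
$$
\lev_{\Phi_\be}\ge\be\max\{0,\,1-\be\kappa'(\be)\}\,|dx|^2
\ge\be_k\bigl(1-\be\kappa'(\be)\bigr)|dx|^2 .
$$
Integrate against $d\be/\be$ from $\be_k$ to $\be_M$. Because $\kappa$ is
increasing,
$$
\int_{\be_k}^{\be_M}\Bigl(\frac1\be-\kappa'(\be)\Bigr)d\be\ge
\log\frac{\be_M}{\be_k}-\kappa(\be_M)+\kappa(\be_k)=h_k(Z).
$$
All other contributions to $\ph^\sharp$ are psh, so (\ref{key}) follows.

{\it The choice of a scale.} Let $Y=(x_0,y)$, $Y'=(x_0,y')$ and
$X=\int_\gamma|dx|$. Let $k$ be the least index with $h_k(Y)\le2$. It exists
because $h_M=0$. We claim that $\be_k^{1/2}X\le2\eta$. This is clear if $k=0$.
Otherwise $h_{k-1}(Y)>2$. Wherever $1\le h_{k-1}\le2$, (\ref{sum}) gives
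$\lev_{\ph^\sharp}\ge\frac1{40}|dh_{k-1}|^2$. Since $\eta<1/7$, it follows that
$h_{k-1}>1$ on all of $\gamma$. By (\ref{key}), $\be_{k-1}^{1/2}X\le\eta$, and
the claim follows.

By (\ref{gauge}), the $(\log K_{\be_k,x_0})$-length of $\gamma$ is at most
$3\eta$. So the angle $\alpha$ between $Y$ and $Y'$ for the kernel
$K_{\be_k,x_0}$ is at most $3\eta$.

{\it Comparison with the slice.} For entire $G$, integration over
$|x-x_0|\le1/\lambda$ gives
$$
\int|G|^2e^{-\psi-\be_M|x-x_0|^2}\ge
\frac\pi{e^2\be_M}\int|G(x_0,\cdot)|^2e^{-\psi(\tau,x_0;\cdot)} .
$$
Hence $\Phi_{\be_M}(Y)\le1+\log K^0_{x_0}(y)$. Since $h_k(Y)\le2$, we obtain
$$
K_{\be_k,x_0}(Y)\le e^3\be_kK^0_{x_0}(y).
$$
Suppose now that the $\ph(\tau,x_0;\cdot)$-distance from $y$ to $y'$ is at least
$1$. By Lemma \ref{decay} and (\ref{angle}), there is a unit vector $g$ of
$H(\psi(\tau,x_0;\cdot))$ with $g(y')=0$ and $|g(y)|^2\ge\frac34K^0_{x_0}(y)$.
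Extend it by (\ref{gauss}) with $\be=\be_k$, and use the extension in
(\ref{angle}). The result is
$$
\sin^2\alpha\ge\frac3{4e^3C_1}>\frac9{256\,C_1}=(3\eta)^2 ,
$$
a contradiction.
\end{proof}

\begin{proposition}\label{separate}
Let $f_1,\dots,f_s\in\rr[z_1,\dots,z_N]$ have depth at most $t$. Suppose that
$N$, $s$ and all $\deg f_i$ are at most $B$, that $\|f_i\|_1\le e^B$, and that
$\max_i|f_i|>1$ everywhere on $\rr^N$. Then there is a vector $g$ of real
polynomials of degree at most $B^{34t}$, with no common complex zero, such that
$|g\cdot g|\le\frac12|g|^2$ at each common complex zero $z$ of the $f_i$ with
$|z|_\infty\le1$.
\end{proposition}

\begin{proof}
We may assume that $t\le N$. Attach each member $f$ of the list
$f_1,\dots,f_s,z_1,\dots,z_N$ to the deepest node of the forest which occurs in
it, or to a root if $f$ is constant. For $f=z_j$, put $\omega_f=\log(1+|z_j|^2)$.
For $f=f_i$, let $z_f$ consist of the variables on the path from the root to the
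node of $f$, and put
$$
\omega_f=\log\bigl(1+|f|^2+(10B)^{-B}(1+|z_f|^2)^B\bigr).
$$
In both cases $\omega_f=\log|G|^2$, where $G$ is a vector of real polynomials of
degree at most $B$ with $1$ and $f$ among its components. Everywhere,
$$
|dG|/|G|\le Be^B(10B)^{B/2}+B\le\tfrac12e^{B^2},
$$
so $\omega_f$ has size $B$. Also, $\lev_{\omega_f}=|G\wedge dG|^2/|G|^4$. Hence
\begin{equation}\label{control}
\lev_{\omega_f}\ge|df|^2/121
\end{equation}
wherever $f$ and the variables in $\omega_f$ have modulus at most $3$.

For a node $v$, write $x$ for its variable, $\tau$ for the variables of its
proper ancestors, and $y$ for those of its proper descendants. Let $\mathcal F_v$
consist of the polynomials attached to $v$ or to a descendant of $v$. We define
$\ph_v(\tau;x,y)$, starting at the leaves, by
$$
\ph_v=B^4\Bigl(\ph^\sharp+\sum_{f\in\mathcal F_v}\omega_f\Bigr),
\qquad\ph(\tau,x;y)=\sum_{c\text{ a child of }v}\ph_c .
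$$
Here $\ph^\sharp$ is given by Lemma \ref{slice}, and is $0$ if $v$ is a leaf. Let
$j$ be the largest number of nodes on a path from $v$ down to a leaf. By induction,
$\ph_v$ is strict of size $B^{21j}$, because
$B^4(B^{16}B^{21(j-1)}+2B^2)\le B^{21j}$. The lemmas apply throughout, because
$AB^{21t+1}\le e^{B^2}$.

We prove the following assertion by induction on $j$.
\begin{quote}
Let $\tau$ be real, with $|\tau|_\infty\le2$. Let $Y$ satisfy
$|f(\tau,Y)|\le2-j/B$ for all $f\in\mathcal F_v$. If the $\ph_v$-distance from
$Y$ to $\bar Y$ is less than $1$, then there is a real $Y^*$ with
$|f(\tau,Y^*)-f(\tau,Y)|\le j/B$ for all $f\in\mathcal F_v$.
\end{quote}
Take a path from $Y$ to $\bar Y$ of $\ph_v$-length less than $1$. The coordinates
$x,y$ belong to $\mathcal F_v$. By (\ref{control}), on any initial part of the
path on which all $f\in\mathcal F_v$ have $|f|\le3$, each $f$ has total variation
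at most $11/B^2\le1/B$. So this bound holds on the whole path.

The imaginary part of $x$ takes opposite values at the two ends. The path
therefore contains a point $Y_1=(x_0,y_1)$ with $x_0$ real. We have
$|f(\tau,Y_1)-f(\tau,Y)|\le1/B$ for $f\in\mathcal F_v$. If $v$ is a leaf, take
$Y^*=Y_1$.

Otherwise, follow the path from $Y_1$ to $\bar Y$, and then follow the conjugate
of its first part from $\bar Y$ to $\bar Y_1=(x_0,\bar y_1)$. Since $\tau$ is
real, conjugation preserves lengths. The new path thus has $\ph^\sharp$-length at
most $B^{-2}\le\eta$, and on it $\int|dx|\le11/B^2\le\eta$. By Lemma \ref{slice},
some path from $y_1$ to $\bar y_1$ has $\ph(\tau,x_0;\cdot)$-length less than
$1$. For each child $c$, its projection to the variables of the subtree of $c$
has $\ph_c$-length less than $1$. Apply the inductive hypothesis to each child,
with the real parameters $(\tau,x_0)$. The resulting real points involve disjoint
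sets of variables, and together with $x_0$ they form a point $Y^*$. Each
$f\in\mathcal F_v$ either depends only on $(\tau,x)$ or belongs to some
$\mathcal F_c$. So $Y^*$ has the required property.

Now let $\ph_0$ be the sum of the $\ph_v$ over the roots. It is strict of size
$B^{21t+1}$ on $\cc^N$. Let $z$ be a common zero of the $f_i$ with
$|z|_\infty\le1$. If the $\ph_0$-distance from $z$ to $\bar z$ were less than
$1$, the assertion would give a real point at which every $|f_i|\le t/B\le1$.
Hence this distance is at least $1$.

The space $H(A\ph_0)$ consists of polynomials of degree at most
$B^{21t+13}\le B^{34t}$. Conjugation of coefficients preserves its norm, so it has
an orthonormal basis $g$ of real polynomials. Then $K(z)=K(\bar z)=|g(z)|^2$,
which is positive at every point, and $K(z,\bar z)=(g\cdot g)(z)$. Lemma
\ref{decay} finishes the proof.
\end{proof}

\section{From separation to sums of squares}

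\begin{proposition}\label{division}
Let $f_1,\dots,f_s$ and the components of a vector $g$ be polynomials in
$\rr[z_1,\dots,z_N]$ of degree at most $k$, where $k,s\ge1$. Suppose that one
component of $g$ is a non-zero constant. Suppose also that, for some $\de>0$, we
have $|g\cdot g|\le\frac23|g|^2$ at each $z\in\cc^N$ with
$\max_i|f_i(z)|\le\de$. Then $-1=\sigma+\sum r_if_i$, with $r_i$ real, $\sigma$
sos, and all terms of degree at most $(4Nk)^5$.
\end{proposition}

\begin{proof}
Let $j=(4Nk)^2$ and $\vartheta=(2/3)^j$. Let $u=(u_a)$ be the $j$-th tensor power
of $g$, so that $u\cdot u=(g\cdot g)^j$ and $|u|=|g|^j$. Let $\Gamma$ be the
vector whose components are all $u_au_b$ and all $f_iu_au_b/(\vartheta\de)$.
Considering separately the points with $\max|f_i|\le\de$ and the others, we see
that
$$
|u\cdot u|\le\vartheta|\Gamma|\quad\text{on }\cc^N .
$$
Let $H$ be the Bergman space with weight
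$(N+1)\bigl(\log|\Gamma|^2+\log(1+|z|^2)\bigr)$. It contains $1$, since $|\Gamma|$
is bounded below. Its elements are polynomials of degree at most
$(N+1)((2j+1)k+1)<(4Nk)^4$, so $\dim H\le(4Nk)^{4N}$. Let $(h_\mu)$ be an
orthonormal basis of $H$ consisting of real polynomials.

Apply (S) to $(u\cdot u)h_\mu$, with $\psi=(N+1)\log(1+|z|^2)$, and take the real
parts of all coefficients. We get
$$
(u\cdot u)h_\mu\equiv\sum_{\nu,a,b}c_{\mu a,\nu b}\,h_\nu u_au_b,
\qquad\sum_{\nu,a,b}c_{\mu a,\nu b}^2\le(N+1)\vartheta^2 .
$$
Here the two sides of the congruence differ by a combination of the $f_iu_au_b$
whose coefficients are real elements of $H$. Multiply by $h_\mu$ and sum over
$\mu$. With $W_{\mu a}=h_\mu u_a$, this gives
$$
Q(W):=\sum_{\mu,a}W_{\mu a}^2-\sum_{\mu,a,\nu,b}c_{\mu a,\nu b}W_{\mu a}W_{\nu b}
\equiv0\pmod{f_1,\dots,f_s}.
$$
The sum of the squares of all the $c_{\mu a,\nu b}$ is at most
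$(N+1)(4/9)^j(4Nk)^{4N}\le\frac14$. So the quadratic form $Q$ is positive
definite. The constant $1$ is a real linear combination $\ell(W)$ of the
$W_{\mu a}$. For small $c>0$, the quadratic form $Q-c\ell^2$ is a sum of squares
of linear forms. Thus $Q(W)=c(1+\sigma)$ with $\sigma$ sos. All terms which occur
have degree at most $3(4Nk)^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{psatz}]
Introduce new variables $y_1,\dots,y_{s+n}$, and put $z=(x,y)$ and
$F_j=y_j^2-q_j(x)$. Hanging $y_j$ below the deepest variable of $q_j$, or making
it a root if $q_j$ is constant, we see that the $F_j$ have depth at most $t+1$.

Let $\de'=\de/(4m)$. Suppose that $|F_j|\le\de'$ for all $j$ at a real point
$(x,y)$. Then $q_j(x)\ge-\de'$ for all $j$, and in particular $|x_i|\le1+\de'$.
Moving $x$ to the nearest point of the cube changes each of $q_1,\dots,q_s$ by at
most $(1+\de')^m-1\le\de/2$. At that point they all exceed $-\de$, contrary to
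hypothesis. Hence $\max_j|F_j|>\de'$ at every real point.

Let $R=(6n)^m$. Proposition \ref{separate} applies to the polynomials
$F_j(Rz)/\de'$, with $B$ bounded by a fixed power of $2nsm\log(e/\de)$. After
rescaling, it gives a nowhere vanishing vector $g_1$ of degree at most
$B^{34(t+1)}$. We have $|g_1\cdot g_1|\le\frac12|g_1|^2$ at the common zeros of
the $F_j$ with $|z|_\infty\le R$. By compactness, there are $c>0$ and
$0<\de''\le1$ such that $g_2=(c,g_1)$ satisfies
$|g_2\cdot g_2|\le\frac23|g_2|^2$ whenever $|z|_\infty\le R$ and
$\max|F_j(z)|\le\de''$.

For the remaining points, let $g_0=(1,x_1,\dots,x_n,y_{s+1},\dots,y_{s+n})$.
Suppose that $\max|F_j(z)|\le1$. Then $|g_0\cdot g_0|\le1+2n\le3n$. If
$|g_0|^2\ge6n$, then $|g_0\cdot g_0|\le\frac12|g_0|^2$. If $|g_0|^2<6n$, then
$|y_j|^2\le1+(6n)^{m/2}$ for $j\le s$, and so $|z|_\infty\le R$. The ratio
$|g\cdot g|/|g|^2$ is at most $1$ and is multiplicative under tensor products.
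Therefore $g=g_0\otimes g_2$ and the $F_j$ satisfy the hypotheses of Proposition
\ref{division}, with $\de''$ in place of $\de$.

We obtain $-1\equiv\sum_ia_i^2$ modulo the $F_j$, with $\deg a_i\le B^{O(t)}$.
The quotient ring is a free $\rr[x]$-module with basis $y_J=\prod_{j\in J}y_j$.
Reduce each $a_i$ to the form $\sum_Ja_{iJ}(x)y_J$, and compare the coefficients
of $y_\emptyset$. This gives
$$
-1=\sum_J\Bigl(\sum_ia_{iJ}^2\Bigr)\prod_{j\in J}q_j .
$$
The reduction multiplies degrees by at most $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
Normalize $p$ so that $\|p\|_1=1$, and let $\mu\le1$ be its minimum on the
sphere. By the polarization formula, the coefficient of $x^\alpha$ has modulus at
most $e^m\,m!/\alpha!$ times the maximum of $p$ on the sphere. Hence
$\mu\ge(en)^{-m}\ep(p)$.

Take a rooted tree decomposition with bags of size at most $w+1$ and at most $n$
nodes. By repeating bags, we may arrange that each node has at most two children,
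and that there are at most $2n$ nodes. The variables of a monomial of $p$ form a
clique, and so lie in a bag. Distribute the terms of $p$ and of
$\frac1n\sum x_i^2$ among bags containing their variables, so that $p=\sum p_a$
and $\frac1n\sum x_i^2=\sum r_a$.

Introduce variables $u_a,v_a$ for each node $a$, and let $o$ be the root. Take
for the $q_j$ the polynomials
$$
\pm\tfrac14\Bigl(u_a-p_a-\sum_bu_b\Bigr),\quad
\pm\tfrac14\Bigl(v_a-r_a-\sum_bv_b\Bigr),\quad
\pm\tfrac14\bigl(v_o-\tfrac1n\bigr),\quad-u_o ,
$$
where $b$ runs over the children of $a$. Add to the bag of $a$ the new variables
of $a$ and of its children. This shows that the $q_j$ have depth at most
$(w+7)(1+\log_2(5n))$.

Let $\de=2^{-m}\mu/(20n^2)$. Suppose that every $q_j$ exceeds $-\de$ at some
point. Summing over the nodes gives $p(x)\le9n\de$ and
$|x|^2\ge1-10n^2\de\ge\frac12$. But then $p(x)\ge2^{-m}\mu>9n\de$, which is
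absurd. So Theorem \ref{psatz} applies, and
$\log(e/\de)=O(m\log n+\log(1/\ep(p)))$.

In the resulting identity, replace $u_a$ and $v_a$ by the sums of the $p_b$ and
of the $r_b$ over the subtree of $a$, and restrict to the sphere. The polynomials
with a sign $\pm$ vanish, and $-u_o$ becomes $-p$. Each of the other factors has
the form $1-U^2$, with $\|U\|_1\le1$ and $\deg U\le m$. Such a factor agrees on
the sphere with a sos polynomial of degree at most $4m$. Indeed, on the sphere,
$$
1\pm x^\alpha=\tfrac12(1\pm x^\alpha)^2
+\tfrac12\Bigl(\bigl(\textstyle\sum x_i^2\bigr)^{|\alpha|}-x^{2\alpha}\Bigr),
$$
and the right side is sos. Each of $1\pm U$ is a non-negative combination of these
expressions and $1$. Consequently
$$
\sigma_1p=1+\sigma_0\quad\text{on }S^{n-1},
$$
where $\sigma_0$ and $\sigma_1$ are sos of degree at most
$(nm\log(e/\ep(p)))^{O((w+1)\log n)}$.

Average this identity over $x\mapsto\pm x$. Each square is then replaced by the
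square of its even part plus the square of its odd part. Multiplying monomials by
suitable powers of $\sum x_i^2$, we can make each of these parts homogeneous
without changing it on the sphere. Further powers of $\sum x_i^2$ bring the
squares to any sufficiently large common even degree. We get sos forms $h$ and
$h'$, of degrees $2k$ and $2k+m$, with $hp=h'$ on the sphere and hence
everywhere. Here $2k$ may be taken to be $\max(\deg\sigma_0,\deg\sigma_1)$. Since
$hp\ge1$ on the sphere, $h$ is pd.

For the exponent $Cn$, use instead the three polynomials $-p$ and
$\pm(\sum x_i^2-1)/(n+1)$, which have depth at most $n$. The same $\de$ serves,
and the rest of the argument is unchanged.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rank}]
Again let $\|p\|_1=1$. Regard $p$ as a polynomial in $x_{k+1},\dots,x_n$, and let
$W_k\subseteq\rr[x_1,\dots,x_k]$ be the span of its coefficients. Then
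$\dim W_k\le w$ and $W_k\subseteq\sum_jx_k^jW_{k-1}$. By Auerbach's lemma, $W_k$
has a basis $(U_{ki})_i$ such that the basis vectors and the coordinate
functionals all have norm $1$ for $\|\cdot\|_1$. We may take $U_{01}=1$ and
$U_{n1}=p$. It follows that
$$
U_{ki}=\sum_lc_{kil}(x_k)\,U_{k-1,l},\qquad\|c_{kil}\|_1\le1,\quad
\deg c_{kil}\le m .
$$
Put $u_{01}=1$ and $v_0=0$, and take for the $q_j$ the polynomials
$$
\pm\frac{u_{ki}-\sum_lc_{kil}(x_k)u_{k-1,l}}{w+1},\quad
\pm\frac{v_k-v_{k-1}-x_k^2/n}4,\quad\pm\frac{v_n-1/n}4,\quad-u_{n1}.
$$
Each of them involves only variables with two consecutive indices $k$. Repeated
bisection of the range of $k$ shows that the depth is at most
$(w+2)(1+\log_2n)$. If every $q_j$ exceeds $-\de$ at a point of the cube, then
$|u_{ki}-U_{ki}(x)|\le(w+1)^{k+1}\de$, by induction on $k$. As before, this is
impossible for $\de=2^{-m}\mu/(20n^2(w+1)^{n+1})$. Apply Theorem \ref{psatz},
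substitute $U_{ki}$ for $u_{ki}$ and $\frac1n\sum_{i\le k}x_i^2$ for $v_k$, and
finish as in the proof of Theorem \ref{forms}.
\end{proof}

We close with an example and a question. Consider a recurrence
$\xi_{k+1}=P_k(\xi_k,a_k)$ of length $n$. Let the $P_k$ be quadratic maps with
bounded coefficients, and let the states $\xi_k$ and the inputs $a_k$ lie in cubes
of fixed dimension. Impose a bounded number of further quadratic inequalities at
each step. Eliminating the states produces polynomials whose degree can be $2^n$.
Nevertheless, if the system is infeasible with a margin of $\exp(-n^{O(1)})$, then
Theorem \ref{psatz} refutes it in degree $n^{O(\log n)}$.

The margin enters the proof through the number of scales $\be_k$ in Lemma
\ref{slice} and through the factor $E$ in Lemma \ref{decay}. We do not know
whether it can be removed from Theorem \ref{forms} while keeping a
quasi-polynomial bound. Nor do we know whether every psd quartic has a
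denominator of degree polynomial in $n$.

\begin{thebibliography}{99}

\bibitem{Ar} Artin, E., \emph{\"Uber die Zerlegung definiter Funktionen in
Quadrate}, Abh. Math. Sem. Univ. Hamburg, \textbf{5} (1927), 100--115.

\bibitem{Be} Berndtsson, B., \emph{Subharmonicity properties of the Bergman
kernel and some other functions associated to pseudoconvex domains}, Ann. Inst.
Fourier, \textbf{56} (2006), 1633--1662.

\bibitem{BM} Bienstock, D. and G. Mu\~noz, \emph{LP formulations for polynomial
optimization problems}, SIAM J. Optim., \textbf{28} (2018), 1121--1150.

\bibitem{BGP} Blekherman, G., J. Gouveia and J. Pfeiffer, \emph{Sums of squares
on the hypercube}, Math. Z., \textbf{284} (2016), 41--54.

\bibitem{BSV} Blekherman, G., G. G. Smith and M. Velasco, \emph{Sharp degree
bounds for sum-of-squares certificates on projective curves}, J. Math. Pures
Appl., \textbf{129} (2019), 61--86.

\bibitem{Bl} Blomenhofer, A. T., S. Gribling, D. Henrion, M. Korda, P. Kumar,
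V. Magron, L. Slot, L. F. Vargas and J. Vera, \emph{Optimal degree bounds for
sum-of-squares representations}, arXiv:2610.24638 (2026).

\bibitem{BGHK} Bodlaender, H. L., J. R. Gilbert, H. Hafsteinsson and T. Kloks,
\emph{Approximating treewidth, pathwidth, frontsize, and shortest elimination
tree}, J. Algorithms, \textbf{18} (1995), 238--255.

\bibitem{Br} Brownawell, W. D., \emph{Bounds for the degrees in the
Nullstellensatz}, Ann. of Math., \textbf{126} (1987), 577--591.

\bibitem{CD} Catlin, D. W. and J. P. D'Angelo, \emph{A stabilization theorem for
Hermitian forms and applications to holomorphic mappings}, Math. Res. Lett.,
\textbf{3} (1996), 149--166.

\bibitem{De} Delin, H., \emph{Pointwise estimates for the weighted Bergman
projection kernel in $\cc^n$, using a weighted $L^2$ estimate for the
$\bar\partial$ equation}, Ann. Inst. Fourier, \textbf{48} (1998), 967--997.

\bibitem{Dem} Demailly, J.-P., \emph{Estimations $L^2$ pour l'op\'erateur
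$\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une
vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup.,
\textbf{15} (1982), 457--511.

\bibitem{FF} Fang, K. and H. Fawzi, \emph{The sum-of-squares hierarchy on the
sphere and applications in quantum information theory}, Math. Program.,
\textbf{190} (2021), 331--360.

\bibitem{GV} Grigoriev, D. and N. Vorobjov, \emph{Complexity of Null- and
Positivstellensatz proofs}, Ann. Pure Appl. Logic, \textbf{113} (2002), 153--160.

\bibitem{Hi} Hilbert, D., \emph{\"Uber die Darstellung definiter Formen als Summe
von Formenquadraten}, Math. Ann., \textbf{32} (1888), 342--350.

\bibitem{Ho} H\"ormander, L., \emph{$L^2$ estimates and existence theorems for
the $\bar\partial$ operator}, Acta Math., \textbf{113} (1965), 89--152.

\bibitem{KMR} Korda, M., V. Magron and R. R\'{\i}os-Zertuche, \emph{Convergence
rates for sums-of-squares hierarchies with correlative sparsity},
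arXiv:2303.14824 (2023).

\bibitem{Kr} Krivine, J.-L., \emph{Anneaux pr\'eordonn\'es}, J. Analyse Math.,
\textbf{12} (1964), 307--326.

\bibitem{LPR} Lombardi, H., D. Perrucci and M.-F. Roy, \emph{An elementary
recursive bound for effective Positivstellensatz and Hilbert's 17th problem},
Mem. Amer. Math. Soc., \textbf{263} (2020), no. 1277.

\bibitem{MML} Mai, N. H. A., V. Magron and J.-B. Lasserre, \emph{A sparse version
of Reznick's Positivstellensatz}, arXiv:2002.05101 (2020).

\bibitem{Oh} Ohsawa, T., \emph{On the extension of $L^2$ holomorphic functions
II}, Publ. Res. Inst. Math. Sci., \textbf{24} (1988), 265--275.

\bibitem{Po} P\'olya, G., \emph{\"Uber positive Darstellung von Polynomen},
Vierteljschr. Naturforsch. Ges. Z\"urich, \textbf{73} (1928), 141--145.

\bibitem{Re1} Reznick, B., \emph{Uniform denominators in Hilbert's Seventeenth
Problem}, Math. Z., \textbf{220} (1995), 75--98.

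\bibitem{Re2} Reznick, B., \emph{On the absence of uniform denominators in
Hilbert's 17th problem}, Proc. Amer. Math. Soc., \textbf{133} (2005), 2829--2834.

\bibitem{Sk} Skoda, H., \emph{Application des techniques $L^2$ \`a la th\'eorie
des id\'eaux d'une alg\`ebre de fonctions holomorphes avec poids}, Ann. Sci.
\'Ecole Norm. Sup., \textbf{5} (1972), 545--579.

\bibitem{St} Stengle, G., \emph{A Nullstellensatz and a Positivstellensatz in
semialgebraic geometry}, Math. Ann., \textbf{207} (1974), 87--97.

\end{thebibliography}
\end{document}
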